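\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[centering, margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\bA{\mathbb A} \def\bC{\mathbb C} \def\bN{\mathbb N} \def\bP{\mathbb P}
\def\bQ{\mathbb Q} \def\bR{\mathbb R} \def\bZ{\mathbb Z}
\def\cB{\mathcal B} \def\cC{\mathcal C} \def\cK{\mathcal K} \def\cN{\mathcal N}
\def\cP{\mathcal P} \def\cR{\mathcal R} \def\cS{\mathcal S} \def\cX{\mathcal X}
\def\fd{\mathfrak d}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The exponent for monic $A_4$ quartics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R32 (primary); 11C08, 11G35 (secondary)}
\keywords{Galois theory, Bombieri--Lang, Mahler measure}

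\begin{abstract}
We prove that $H^{1+o(1)}$ monic quartics with integer coefficients in $[-H,H]$ have Galois group $A_4$. This replaces the exponent $2.91$ of Chow and Dietmann by the correct one. More generally, for each squarefree $D$ we count the quartics with group $A_4$ or $S_4$ whose discriminant is $D$ times a square. The exponent is $2$ for $D=-3$, it is $5/4$ for $D=-1$, and it is $1$ for every other $D$. In degree $n$ we obtain the conjectured bound $O_{n,\eps}(H^{n/2+\eps})$ for $A_n$ polynomials. The upper bounds use the recent uniform Bombieri--Lang theorem of Alp\"oge et al.
\end{abstract}
\maketitle

\section{Introduction}

Fix $n \ge 3$, and let
\[
f(X) = X^n + a_1X^{n-1} + \cdots + a_n
\]
range over the integer polynomials of \emph{height} $\max_i |a_i|$ at most $H$. Denote the discriminant of $f$ by $\Delta(f)$ and its Galois group by $G_f$. For a transitive group $G \le S_n$, let $N_G(H)$ count the irreducible $f$ for which $G_f$ is conjugate to $G$. We are interested in the rate at which $N_G(H)$ grows, above all when $G = A_4$.

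\subsection{Van der Waerden's conjecture}

Write $E_n(H)$ for the number of $f$ with $G_f \not\simeq S_n$, and $R_n(H) \asymp H^{n-1}$ for the number of reducible $f$. Van der Waerden \cite{vdW} predicted that $E_n(H) \sim R_n(H)$. Chow and Dietmann \cite{CD} confirmed this in degrees three and four, by proving that
\begin{equation} \label{CDbound}
E_3(H) - R_3(H) \ll_\eps H^{3/2+\eps}, \qquad E_4(H) - R_4(H) \ll_\eps H^{\frac52 + \frac1{\sqrt6} + \eps}.
\end{equation}
Bhargava \cite{Bha} then showed that $E_n(H) \ll_n H^{n-1}$ in every degree.

For later developments we follow the account of Ben-Porath \cite[\S 1]{BP}. Wang and Xiao found that $E_3(H) - R_3(H) \asymp H(\log H)^3$. The prediction was established for $n \ge 40$ by Anderson et al., and proofs for all $n \ge 5$ were reported by Entin. Using the uniform Bombieri--Lang theorem of Alp\"oge et al.\ \cite{UBL}, Ben-Porath bounded $E_n(H) - R_n(H)$ with exponent $11/3+\eps$ for $n=5$ and $\lceil n/2 \rceil + 1$ for $n \ge 6$. He also announced the exponent $\lceil n/2 \rceil + \eps$ for $n \ge 8$.

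\subsection{Alternating quartics}

The quartic exponent in \eqref{CDbound} comes from the group $A_4$. The estimates in \cite{CD} are
\begin{gather*}
N_{D_4}(H) \asymp H^2(\log H)^2, \qquad N_{V_4}(H) + N_{C_4}(H) \ll H^2 \log H, \\
H \ll N_{A_4}(H) \ll_\eps H^{\frac52 + \frac1{\sqrt6} + \eps}.
\end{gather*}
According to \cite[\S 1.1]{BP}, estimates of Entin give $E_4(H) - R_4(H) \asymp H^2(\log H)^2$, and hence $N_{A_4}(H) \ll H^2 (\log H)^2$. We know that work only through this report. Our main result determines the exponent.

\begin{thm} \label{main}
For every $\eps > 0$,
\[
H (\log H)^3 \ll N_{A_4}(H) \ll_\eps H^{1+\eps}.
\]
\end{thm}

\noindent The substance is the upper bound, since the lower bound comes from a single number field. It follows that
\[
E_4(H) = R_4(H) + N_{D_4}(H) + N_{V_4}(H) + N_{C_4}(H) + O_\eps(H^{1+\eps}),
\]
and that the error is not $O(H)$. We do not determine the exact order of $N_{A_4}(H)$.

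As $N_{V_4}(H) \gg H^{3/2}$ by \cite[\S 7.1]{CD}, the group $A_4$ is rarer than its subgroup $V_4$ by a power of $H$. So two questions of Bary-Soroker, Ben-Porath and Matei \cite[Problems 1.4 and 1.5]{BBM} have negative answers in degree four. They asked whether almost all polynomials with square discriminant have group $A_n$, and whether a group always occurs at least as often as each of its subgroups, up to a constant.

\subsection{Other discriminants and other degrees}

Call a quartic \emph{primitive} if its Galois group is $A_4$ or $S_4$. For a squarefree integer $D$, let $F_D(H)$ count the primitive, monic, integer quartics of height at most $H$ whose discriminant is $D$ times a square. Thus $F_1 = N_{A_4}$. Exactly two values of $D$ behave differently from the rest.

\begin{thm} \label{twists}
Let $D$ be a squarefree integer, and put
\[
\theta_D = \begin{cases} 2, & \text{if } D = -3, \\ 5/4, & \text{if } D = -1, \\ 1, & \text{otherwise.} \end{cases}
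\]
Then $H^{\theta_D} \ll_D F_D(H) \ll_{D,\eps} H^{\theta_D + \eps}$.
\end{thm}

The first part of the argument works in any degree.

\begin{thm} \label{alldeg}
Let $n \ge 3$, and let $D$ be a squarefree integer. Put $\beta_n = n/2$ if $n$ is even, and $\beta_n = \frac{n-1}2 + \frac2{n+1}$ if $n$ is odd. The number of monic integer polynomials of degree $n$ and height at most $H$ whose discriminant is $D$ times a non-zero square is $O_{n,D,\eps}(H^{\beta_n + \eps})$.
\end{thm}

It was conjectured in \cite[Conjecture 1.1]{BBM} that $H^{n/2} \ll N_{A_n}(H) \ll H^{n/2+\eps}$ for $n \ge 4$. Our theorems give the upper bound for all $n$, and refute the lower bound for $n=4$ and for odd $n \ge 5$. For even $n \ge 8$, the upper bound is also contained in the announcement in \cite{BP} mentioned above.

\subsection{Differential forms, symmetry, and clusters of roots}

All of our upper bounds depend on the uniform Bombieri--Lang theorem, through the consequence quoted as Theorem \ref{UBLthm}. By \cite[Remark 2.17]{BP}, the available proof of the uniform Bombieri--Lang theorem is a formal one, in Lean. We use the result as a black box, and we do not claim that our implied constants are effective.

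We take two ideas from Ben-Porath \cite{BP}. One is to adjoin many small auxiliary variables before cutting a variety into slices of general type. The other is to contract an $A_n$-invariant volume form with vector fields. Applied to the fourfold $w^2 = D\Delta(f)$, the first idea gives the bound $O(H^{1+\eps})$ outside a proper closed subset, which it does not identify.

The main task is to deal with that subset. The fourfolds for different $D$ are isomorphic over $\bC$, so Theorem \ref{twists} shows that their complex geometry alone cannot give an exponent below $2$. We first arrange for the subset to be stable under affine changes of the variable $X$, so that each threefold in it lies above a curve. By Riemann--Roch on this curve, either the threefold carries a differential form to which the method applies again, or it consists of the translates of
\[
X^4 + p(u,v)X^2 + q(u,v)X + r(u,v),
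\]
where $p,q,r$ are binary forms of degrees $2,3,4$. For $D \ne -3$, a rationality condition on the local monodromy leaves three kinds of such families. We count these directly, by examining how the roots can cluster. Only one type of cluster produces more than $H^{1+\eps}$ polynomials, and it forces $D=-1$.

\subsection*{Organisation}
The counting criterion is proved in \S \ref{criterion}, and Theorem \ref{alldeg} in \S \ref{anydegree}. The upper bounds in Theorems \ref{main} and \ref{twists} occupy \S \ref{exceptional} and \S \ref{families}. The lower bounds are in \S \ref{lower}.

\subsection*{Notation}
The letter $\eps$ stands for a small positive number that may vary from line to line, and $H$ is large. Implied constants may depend on $\eps$, $n$, $D$ and on the varieties and forms under discussion. For a vector $z$ we write $|z| = \max_i |z_i|$. If $f$ is monic with roots $\xi_i$, its Mahler measure is $M(f) = \prod_i \max(1,|\xi_i|)$, and $M(f) \asymp \max(1,|a_1|,\ldots,|a_n|)$. For a quartic $X^4+aX^3+bX^2+cX+d$ we have $27\Delta = 4I^3 - J^2$, where
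\begin{equation} \label{IJ}
I = 12d - 3ac + b^2, \qquad J = 72bd + 9abc - 27c^2 - 27a^2d - 2b^3.
\end{equation}
The invariant $I$ vanishes whenever there is a triple root.

\section{Counting with a differential form} \label{criterion}

We begin with the statement that we import. Ben-Porath deduces it from the uniform Bombieri--Lang theorem \cite{UBL}, together with a lemma of Davidson and Wooley.

\begin{thm}[{\cite[Proposition 3.6]{BP}}] \label{UBLthm}
Let $Y$ be a geometrically irreducible affine variety over $\bQ$, and let $\psi: Y \to \bA^l$ be a dominant morphism over $\bQ$, where $1 \le l < \dim Y$. Suppose that the geometric generic fibre of $\psi$ is irreducible and of general type. Then there is a proper closed subset $E \subset Y$, defined over $\bQ$, such that the number of rational points of $\psi^{-1}(b) \setminus E$ is bounded uniformly for $b \in \bZ^l$.
\end{thm}

\noindent In \cite{BP}, the components of $\psi$ are required to be integral linear forms in the coordinates of a finite morphism to affine space. This is no restriction, as one can take a closed embedding of $Y$ whose first $l$ coordinates are $\psi$.

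Let $V$ be a geometrically irreducible affine variety over $\bQ$ of dimension $m \ge 1$, and let $\pi: V \to \bA^s$ be a morphism over $\bQ$ with finite fibres. For $U \subseteq V$, put
\[
\cN(U;H) = \# \{ x \in U(\bQ): \pi(x) \in \bZ^s, \ |\pi(x)| \le H \}.
\]
A rational $m$-form $\omega$ on $V_\bC$ defines a measure $|\omega|^2$ on $V(\bC)$. If $\omega = \phi \, dz_1 \wedge \cdots \wedge dz_m$ in local coordinates, it is $|\phi|^2$ times Lebesgue measure. The next result is a version of the auxiliary variable argument of \cite{BP}, with an integral as its hypothesis.

\begin{prop} \label{count}
Let $\alpha > 0$. Suppose that some non-zero rational $m$-form $\omega$ on $V_\bC$ satisfies
\begin{equation} \label{growth}
\int_{|\pi(x)| \le T} |\omega|^2 \ll T^{2\alpha} \qquad (T \ge 1).
\end{equation}
Then for each $\eps > 0$ there is a dense open $U \subseteq V$, defined over $\bQ$, with $\cN(U;H) \ll H^{\alpha+\eps}$.
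\end{prop}

\begin{proof}
Choose a linear map $L: \bA^s \to \bA^m$ with integer coefficients whose kernel avoids the points at infinity of the closure of $\pi(V)$. Then $1+|Lz| \asymp 1+|z|$ on $\pi(V(\bC))$. Replacing $\pi$ by $L \circ \pi$, and $V$ by an affine open subset, we may suppose that $s=m$ and that $\pi$ is \'etale. In particular $\cN(V;H) \ll H^m$, so we may suppose that $\alpha < m$. Take a large integer $d$, and then an integer $k \ge 1$ with
\begin{equation} \label{kchoice}
k+1 < (m-\alpha)d \le k+2.
\end{equation}

Let $\cP$ be the affine space of $m$-tuples of polynomials of degree at most $d$ in $y_1, \ldots, y_k$, and let $\cP_0$ be the subspace on which the constant terms vanish. Define
\[
Y = \{ (x,y,P) \in V \times \bA^k \times \cP: \pi(x) = P(y) \}, \qquad \psi(x,y,P) = P.
\]
Solving for the constant terms identifies $Y$ with $V \times \bA^k \times \cP_0$, so $Y$ is affine and geometrically irreducible. It is \'etale over $\bA^k \times \cP$. Hence $\psi$ is dominant, and each fibre $Y_P$ is \'etale over $\bA^k$.

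\emph{Irreducibility.} The fibre product $Y \times_\cP Y$ is \'etale over $\bA^k \times \bA^k \times \cP$, so its open subset $y \ne y'$ is dense. The values of $P$ at two distinct points can be prescribed freely, so this subset is an affine bundle over $V \times V \times \{ y \ne y' \}$. Therefore $Y \times_\cP Y$ is geometrically irreducible, and it follows that the geometric generic fibre of $\psi$ is irreducible.

\emph{General type.} Write $\omega = \phi \, d\pi_1 \wedge \cdots \wedge d\pi_m$, and put $\Phi(z) = \sum_{\pi(x) = z} |\phi(x)|^2$ for almost all $z \in \bC^m$. By \eqref{growth}, the integral of $\Phi$ over $|z| \le T$ is $O(T^{2\alpha})$. Let $\cB$ be the unit polydisc in $\cP(\bC)$, and put $\langle y \rangle = \max(1,|y|)$. Given $y \in \bC^k$, we have $P(y) \ll \langle y \rangle^d$ on $\cB$, and one of the monomials $1, y_1^d, \ldots, y_k^d$ has modulus $\langle y \rangle^d$. Integrating first over the $m$ coefficients of that monomial gives
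\[
\int_\cB \Phi(P(y)) \, dP \ll \langle y \rangle^{-2md} \langle y \rangle^{2\alpha d}.
\]
By \eqref{kchoice} and Tonelli's theorem, almost every $P \in \cB$ therefore satisfies
\begin{equation} \label{L2}
\int_{\bC^k} \langle y \rangle^2 \, \Phi(P(y)) \, dy < \infty.
\end{equation}

Discarding a further null set, we choose such a $P$ whose coefficients are algebraically independent over $\bQ$, and for which $\phi$ restricts to a non-zero rational function on $Y_P$. Put $\eta = \phi \, dy_1 \wedge \cdots \wedge dy_k$. By \eqref{L2}, the forms $\eta, y_1\eta, \ldots, y_k\eta$ on $Y_P$ are square-integrable. They have no poles on a smooth projective model of $Y_P$, because $|\tau|^{-2}$ is not integrable near $0 \in \bC$. Their ratios $y_1, \ldots, y_k$ are algebraically independent, so the canonical map of the model is generically finite. Thus $Y_P$ is of general type. So is the geometric generic fibre, of which $Y_P$ is a base change.

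\emph{The count.} Let $E \subset V \times \bA^k \times \cP_0$ be given by Theorem \ref{UBLthm}. Integer points are Zariski dense in $\cP_0$, so we can choose $P_0 \in \cP_0(\bZ)$ and a non-zero $h \in \bQ[V][y_1, \ldots, y_k]$ such that $h(x,y) = 0$ whenever $(x,y,P_0) \in E$. Let $U$ be the set of $x$ for which $h(x,\cdot)$ is not the zero polynomial.

For each $x$ counted by $\cN(U;H)$, there are $\gg H^{k/d}$ vectors $y \in \bZ^k$ with $|y| \le H^{1/d}$ and $h(x,y) \ne 0$. This is uniform in $x$, since the degree of $h(x,\cdot)$ is bounded. Each pair $(x,y)$ gives a rational point of $Y \setminus E$ above $P_0 + b$, where $b = \pi(x) - P_0(y) \in \bZ^m$ and $b \ll H$. There are $O(H^m)$ such $b$, each arising $O(1)$ times. Hence
\[
\cN(U;H) \ll H^{m-k/d} \le H^{\alpha + 2/d},
\]
and it suffices to take $d \ge 2/\eps$.
\end{proof}

\section{Arbitrary degree} \label{anydegree}

Here we prove Theorem \ref{alldeg}, and prepare for the quartic case. Let
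\[
\cX = \{ (f,w): f \text{ monic of degree } n, \ w^2 = D\Delta(f) \ne 0 \},
\]
and let $\pi(f,w) = (a_1, \ldots, a_n)$. We need to bound $\cN(\cX;H)$. Let $\cR \subset \bC^n$ be the set of vectors with distinct coordinates. The formulas
\[
f = \prod_i (X - \xi_i), \qquad w = \sqrt D \prod_{i<j} (\xi_i - \xi_j)
\]
define an unramified covering $\cR \to \cX(\bC)$ with group $A_n$. In particular, the affine variety $\cX$ is geometrically irreducible.

The connected group $\Gamma$ of maps $\xi \mapsto \lambda \xi + \mu$, with $\lambda \ne 0$, acts on $\cX$ over $\bQ$. It moves the roots of $f$, and multiplies $w$ by $\lambda^{n(n-1)/2}$. All of its orbits have dimension two. We call a subset of $\cX$ \emph{stable} if $\Gamma$ preserves it. Suppose that a set of rational points is preserved by $\Gamma(\bQ)$. Then the irreducible components of its Zariski closure are stable. They are also geometrically irreducible, since their rational points are dense.

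\begin{lemma} \label{stable}
If the variety $V$ in Proposition \ref{count} is a stable closed subvariety of $\cX$, then $U$ can be chosen to be stable.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ consist of the elements of $\Gamma$ with $\lambda \in \bN$ and $\mu \in \bZ$. Each $\gamma \in \Gamma_0$ takes integer polynomials of height at most $H$ to integer polynomials of height $O_\gamma(H)$, so $\cN(\gamma^{-1}U;H) \ll_\gamma H^{\alpha+\eps}$. Since $V$ is noetherian, finitely many of the open sets $\gamma^{-1}U$ cover their union $U'$, and so $\cN(U';H) \ll H^{\alpha+\eps}$. As $\Gamma_0$ is Zariski dense in $\Gamma$, the complement of $U'$ consists of the points whose whole orbit avoids $U$. This set is stable.
\end{proof}

\begin{lemma} \label{contract}
Let $V \subseteq \cX$ be a stable, geometrically irreducible, closed subvariety over $\bQ$, of dimension $m$. For each $\eps > 0$ there is a stable dense open $U \subseteq V$ with
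\[
\cN(U;H) \ll H^{n-m+1+\eps}.
\]
\end{lemma}

\begin{proof}
Let $W$ be the preimage of $V$ in $\cR$. For $z \in \bC$, the vector field
\[
\partial_z = \sum_{i} \Bigl( \prod_{j \ne i} (z - \xi_j) \Bigr) \frac{\partial}{\partial \xi_i}
\]
is $S_n$-invariant, and its coefficients are $O_z(M(f))$. At any given point $\xi \in \cR$ these vectors span $\bC^n$, as one sees by taking $z = \xi_1, \ldots, \xi_n$. Fix a smooth point of $W$, and choose $n-m$ values of $z$ for which the $\partial_z$ span a complement to the tangent space there. Contracting $d\xi_1 \wedge \cdots \wedge d\xi_n$ with these fields gives an $A_n$-invariant form
\[
\sum_{\# S = m} c_S \, d\xi_S, \qquad d\xi_S = \bigwedge_{i \in S} d\xi_i, \qquad c_S \ll M(f)^{n-m}.
\]
It descends to $\cX_\bC$, and restricts to a non-zero form $\omega$ on $V_\bC$.

On each component of $W$, either $d\xi_S$ vanishes or the projection to the coordinates in $S$ is generically finite. If $|\pi| \le T$ then $\prod_{i \in S} \max(1,|\xi_i|) \ll T$, and this region of $\bC^m$ has volume $O(T^{2+\eps})$. Thus \eqref{growth} holds with $\alpha = n-m+1+\eps$. Now apply Proposition \ref{count} and Lemma \ref{stable}.
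\end{proof}

\begin{proof}[Proof of Theorem \ref{alldeg}]
We show, by induction on the dimension, that $\cN(V;H) \ll H^{\beta_n + \eps}$ for every stable closed $V \subseteq \cX$ over $\bQ$. Passing to the components of the closure of $V(\bQ)$, we may suppose that $V$ is geometrically irreducible, of dimension $m$ say.

If $m \le n/2$, then the trivial bound $O(H^m)$ is enough. If $m \ge n/2+1$, then $n-m+1 \le \lfloor n/2 \rfloor$. We then use Lemma \ref{contract} on $U$, and the inductive hypothesis on $V \setminus U$.

This leaves $m = (n+1)/2$. Letting $\lambda \to 0$ shows that the closure of $\pi(V)$ contains $(X-\mu)^n$ for every $\mu$. It therefore lies in no hyperplane, so its degree is at least $n-m+1 = (n+1)/2$. By Pila's theorem \cite{Pila}, a geometrically irreducible affine variety of dimension $m$ and degree $\delta$ has $O(H^{m-1+1/\delta+\eps})$ integer points of height at most $H$. This gives the exponent $\beta_n + \eps$.
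\end{proof}

\section{The exceptional quartics} \label{exceptional}

From now on $n=4$. For $D=-3$, the upper bound in Theorem \ref{twists} is a case of Theorem \ref{alldeg}. Throughout this section and the next we assume that
\[
D \ne -3.
\]
A \emph{primitive point} is a point $(f,w) \in \cX(\bQ)$ with $f$ primitive. Such points are permuted by $\Gamma(\bQ)$. Let $\cN^*(V;H)$ be the number of primitive points counted by $\cN(V;H)$.

\begin{prop} \label{proper}
Let $V \subsetneq \cX$ be a stable, irreducible, closed subvariety in which primitive points are Zariski dense. Then $\cN^*(V;H) \ll H^{\theta_D + \eps}$.
\end{prop}

This implies the upper bounds in Theorems \ref{main} and \ref{twists}. Indeed, Lemma \ref{contract} supplies a stable dense open $U \subseteq \cX$ with $\cN(U;H) \ll H^{1+\eps}$, and Proposition \ref{proper} applies to each component of the closure of the set of primitive points outside $U$.

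\subsection{Removing the translations}

Write $f(X) = g(X+\mu)$, where $\mu = a_1/4$ and
\[
g(X) = X^4 + pX^2 + qX + r.
\]
This identifies $\cX$ with $\cS \times \bA^1$, where $\cS$ is the variety of pairs $(g,w)$. The variety $V$ becomes $C \times \bA^1$, where $C \subset \cS$ is a geometrically irreducible curve or surface, preserved by the \emph{scalings}
\[
(p,q,r,w) \mapsto (\lambda^2p, \lambda^3q, \lambda^4r, \lambda^6w).
\]
If $f$ is primitive then $qr \ne 0$. If $f$ has integer coefficients then $p,q,r \in \frac1{256}\bZ$.

Let $\xi_1, \ldots, \xi_4$ be the roots of $g$, and put
\[
\rho = \max(|p|^{1/2}, |q|^{1/3}, |r|^{1/4}), \qquad \Lambda = \min_j \prod_{i \ne j} \max(1, |\xi_i - \xi_j|).
\]
The roots sum to zero, so the set of roots has diameter $\asymp \rho$. Let $\sigma_2$ and $\sigma_3$ be the least diameters of a set of two roots and of a set of three roots. The three distances from any $\xi_j$ to the other roots, in increasing order, are $\gg \sigma_2, \sigma_3, \rho$ respectively. Their product is $\gg |w|/\rho^3$. Hence
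\begin{equation} \label{Lambda}
\Lambda \gg \rho \max(1,\sigma_3) \max(1,\sigma_2), \qquad \Lambda \gg |w|/\rho^3.
\end{equation}
Given $\mu \in \bC$, let $\xi_j$ be a root nearest to $\mu$. Then $|\xi_i - \xi_j| \le 2|\xi_i - \mu|$ for all $i$, and so
\begin{equation} \label{translate}
M(g(X+\mu)) \ge \tfrac18 \Lambda \max(1, \min_j |\mu - \xi_j|).
\end{equation}

Let $\cK(C;Z)$ count the primitive points of $C$ with $p,q,r \in \frac1{256}\bZ$ and $\Lambda \le Z$. By \eqref{translate}, a point of $C$ gives $O(H/\Lambda)$ integer polynomials of height at most $H$, and gives none unless $\Lambda \ll H$. Summing over dyadic ranges of $\Lambda$, we see that for $\theta \ge 1$,
\begin{equation} \label{transfer}
\cK(C;Z) \ll Z^{\theta+\eps} \quad (Z \ge 1) \qquad \Longrightarrow \qquad \cN^*(C \times \bA^1;H) \ll H^{\theta+\eps}.
\end{equation}

Suppose that $C$ is a curve, and so a single scaling orbit. Fix a primitive point on it. Any other is obtained by a scaling with $\lambda^3, \lambda^4 \in \bQ$, so $\lambda \in \bQ$. For the points counted by $\cK(C;Z)$, the denominator of $\lambda$ is bounded, and $\lambda \ll \rho \ll Z$. Thus
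\begin{equation} \label{orbit}
\cK(C;Z) \ll Z \qquad \text{for each scaling orbit } C.
\end{equation}
This proves Proposition \ref{proper} when $C$ is a curve. It also lets us discard finitely many orbits when $C$ is a surface, as we assume from here on.

\subsection{A dichotomy}

\begin{lemma} \label{dichotomy}
At least one of the following holds.
\begin{enumerate}
\item We have $\cN^*(V;H) \ll H^{1+\eps}$.
\item The surface $C$ is parametrised birationally by binary forms $p,q,r,w \in \bQ[u,v]$ of degrees $2,3,4,6$, where $p$ may be zero. Moreover, the numbers
\[
\nu_t = \min \Bigl( \frac{\ord_t p}2, \frac{\ord_t q}3, \frac{\ord_t r}4 \Bigr) \qquad (t \in \bP^1(\overline \bQ))
\]
satisfy $\sum_t \nu_t < 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda = r/q$. Scaling identifies the open subset $qr \ne 0$ of $C$ with the product of the punctured $\lambda$-line and a curve. Let $\cC$ be the smooth projective model of this curve. Then
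\[
(p,q,r,w) = (\lambda^2p_0, \lambda^3q_0, \lambda^4r_0, \lambda^6w_0), \qquad p_0,q_0,r_0,w_0 \in \bQ(\cC).
\]
For $t \in \cC(\overline \bQ)$ define
\[
\kappa_t = \min \Bigl( \frac{\ord_t p_0}2, \frac{\ord_t q_0}3, \frac{\ord_t r_0}4 \Bigr), \qquad \text{and let} \quad \fd = -\sum_t \lfloor \kappa_t \rfloor \, [t].
\]
The map $(p_0^6 : q_0^4 : r_0^3)$ from $\cC$ to $\bP^2$ is non-constant, since $C$ contains infinitely many orbits. It pulls a line back to a divisor of degree $-12 \sum_t \kappa_t$, so $\sum_t \kappa_t < 0$. The divisor $\fd$ is therefore of positive degree, and it is defined over $\bQ$. By Riemann--Roch, the differentials $\eta$ on $\cC$ with $\ord_t \eta \ge \lfloor \kappa_t \rfloor$ for all $t$ form a space of dimension
\[
\operatorname{genus}(\cC) - 1 + \deg \fd.
\]

Suppose first that this space contains some $\eta \ne 0$. Write $\rho = |\lambda| \rho_0$, where $\rho_0$ is a function on $\cC(\bC)$. In a local parameter $\tau$ at $t$ we have $\rho_0 \asymp |\tau|^{\kappa_t}$. Since $\ord_t \eta - \kappa_t > -1$, the integral of $\rho_0^{-2}|\eta|^2$ over $\cC(\bC)$ is finite. Integrating first over $\lambda$, we obtain
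\[
\int_{\rho \le Z} |d\lambda \wedge \eta|^2 \ll Z^2.
\]
By \eqref{Lambda} and \eqref{translate}, the condition $|\pi| \le T$ forces $\rho \ll T$, and confines $\mu$ to a set of area $O(T^2/\max(1,\rho)^2)$. Summing over dyadic ranges of $\rho$ gives
\[
\int_{|\pi| \le T} |d\mu \wedge d\lambda \wedge \eta|^2 \ll T^2 \log (2T).
\]
Proposition \ref{count} and Lemma \ref{stable} provide a stable dense open $U \subseteq V$ with $\cN(U;H) \ll H^{1+\eps}$. Its complement is a finite union of orbits, to which \eqref{transfer} and \eqref{orbit} apply. So (1) holds.

Otherwise $\cC$ has genus zero and $\deg \fd = 1$. Let $u_0,v_0$ be a $\bQ$-basis of the Riemann--Roch space $L(\fd)$. Then $(u_0:v_0)$ identifies $\cC$ with $\bP^1$, and $L(j\fd)$ consists of the forms of degree $j$ in $u_0,v_0$. By construction $p_0 \in L(2\fd)$, $q_0 \in L(3\fd)$ and $r_0 \in L(4\fd)$. It follows that $w_0^2 \in L(12\fd)$, and so $w_0 \in L(6\fd)$. Taking $(u,v) = (\lambda u_0, \lambda v_0)$ gives the required parametrisation. Finally, $\min(\ord_t u_0, \ord_t v_0) = \lfloor \kappa_t \rfloor$ for every $t$. Hence $\nu_t = \kappa_t - \lfloor \kappa_t \rfloor$, and $\sum_t \nu_t = 1 + \sum_t \kappa_t < 1$.
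\end{proof}

\section{Three kinds of family} \label{families}

To finish the proof of Proposition \ref{proper}, we assume the second alternative of Lemma \ref{dichotomy} and show that
\begin{equation} \label{goal}
\cK(C;Z) \ll Z^{\theta_D + \eps}.
\end{equation}
Outside finitely many orbits, each rational point of $C$ comes from some $(u,v) \in \bQ^2$. By \eqref{orbit}, we need only count these pairs.

\subsection{Local monodromy}

Since primitive points are dense in $C$, the quartic $g$ and its cubic resolvent
\begin{equation} \label{resolvent}
X^3 + 2pX^2 + (p^2-4r)X - q^2
\end{equation}
are irreducible over $\bQ(u,v)$. After dehomogenising, we regard $g$ as a polynomial over the function field of $\bP^1$. Its Galois group over $\overline \bQ(\bP^1)$ is generated by inertia groups, and is contained in $A_4$ because $\Delta(g) = w^2/D$. Each inertia group is therefore trivial, or generated by a double transposition, or generated by a $3$-cycle.

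\begin{lemma} \label{threecycle}
The inertia group at a rational point of $\bP^1$ cannot be generated by a $3$-cycle.
\end{lemma}

\begin{proof}
Suppose that it is, and work over the completion $K = \bQ((\tau))$. Inertia is normal in the decomposition group, so the unique root that it fixes lies in $K$. Any other root generates a totally and tamely ramified cubic extension of $K$. Such an extension is obtained by adjoining a cube root, so its discriminant is $-3$ times a square. The same then holds for $\Delta(g)$. Thus $-3D$ is a square in $K$, and hence in $\bQ$, contrary to $D \ne -3$.
\end{proof}

The number $\nu_t$ is the least valuation at $t$ of a root of $g$, so its denominator divides the order of inertia. Hence $\nu_t \in \{0, \frac13, \frac12, \frac23\}$. Conjugate points have the same $\nu_t$, and by Lemma \ref{threecycle} the values $\frac13$ and $\frac23$ occur only at irrational points. As $\sum_t \nu_t < 1$, there are just three possibilities:
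\begin{itemize}
\item[I.] all $\nu_t$ vanish;
\item[II.] $\nu_t = \frac12$ at one rational point, and $\nu_t = 0$ elsewhere;
\item[III.] $\nu_t = \frac13$ at two conjugate quadratic points, and $\nu_t = 0$ elsewhere.
\end{itemize}

We shall twice use the following remark. Suppose that $p,q,r$ are weighted homogeneous polynomials over $\bQ$ in two variables, with no common complex zero except the origin. Then both variables are integral over $\bQ[p,q,r]$. Their rational values therefore have bounded denominators when $p,q,r \in \frac1{256}\bZ$.

\subsection{Case I}

Here $u$ and $v$ have bounded denominators, and $\rho \asymp |u|+|v|$. By compactness, it suffices to count the pairs for which $(u:v)$ lies in a small neighbourhood of a given $t \in \bP^1(\bR)$. Let $\ell(u,v)$ be a non-zero real linear form vanishing at $t$. We claim that $\sigma_3 \gg |\ell|$ there.

If $g$ has no triple root at $t$, then $\sigma_3 \gg \rho$ and the claim is clear. Otherwise exactly three roots meet at $t$, since $\nu_t = 0$. Let $e > 0$ be the least valuation of a difference of two of them. Their Puiseux expansions give
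\[
\sigma_3 \asymp \rho \, (|\ell|/\rho)^e,
\]
so we need to prove that $e \le 1$. The form $\Delta(g)$ has degree $12$, and vanishes to order at least $6e$ at $t$. If $e > 1$, then $t$ has no other conjugate, so it is rational. Inertia at $t$ fixes the fourth root, and is therefore trivial by Lemma \ref{threecycle}. So $e$ is an integer, whence $e \ge 2$ and $t$ is the only zero of $\Delta(g)$. Now all inertia groups are trivial, and the roots of $g$ are linear forms in $u,v$. But two distinct linear forms cannot agree to order two at $t$. This proves the claim.

By \eqref{Lambda}, we have $\Lambda \gg \rho \max(1,|\ell|)$. In each dyadic range $\rho \asymp T$, with $1 \ll T \ll Z$, there are $O(T \cdot Z/T)$ pairs with $\ell \ll Z/T$. Hence $\cK(C;Z) \ll Z \log (2Z)$.

\subsection{Case II}

Change coordinates so that the special point is $u=0$. Then $p,q,r,w$ are divisible by $u,u^2,u^2,u^3$ respectively. With $s = uv$, we can write
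\[
p = p_1s + p_2u^2, \quad q = u(q_1s + q_2u^2), \quad r = r_1s^2 + r_2su^2 + r_3u^4, \quad w = W(s,u^2),
\]
where $W$ is a cubic form over $\bQ$. Since $\nu_t = \frac12$ at $u=0$, we have $(p_1,r_1) \ne (0,0)$. As polynomials in $u$ and $s$, then, $p,q,r$ vanish simultaneously only at the origin. So $u$ and $s$ have bounded denominators, and $\rho \asymp |u| + |s|^{1/2}$.

\begin{lemma} \label{separable}
At least two points of $\bP^1$ have inertia of order three, and $W$ has no repeated factor.
\end{lemma}

\begin{proof}
Suppose that no inertia group has order three. Then the Galois group of $g$ over $\overline \bQ(\bP^1)$ lies in $V_4$, so \eqref{resolvent} splits over $\overline \bQ(u,s)$. Its roots are integral over $\overline \bQ[u,s]$ and have weight two, so they are linear forms in $s$ and $u^2$. These forms are conjugate over $\bQ$, by irreducibility. Their product $q^2$ vanishes when $u=0$, so all three do. This gives $p_1 = r_1 = 0$, a contradiction.

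A point with inertia of order three is irrational by Lemma \ref{threecycle}, and its conjugates have the same property. It gives an irrational zero of $W(s,1)$, and a rational cubic form with an irrational zero has no repeated factor.
\end{proof}

\begin{lemma} \label{minusone}
If $r_1 = 0$, then $D = -1$.
\end{lemma}

\begin{proof}
Put $u=1$. Then $g = g_1(X) + sg_2(X)$, where $g_1$ is a monic quartic and $g_2 = p_1X^2 + q_1X + r_2$ with $p_1 \ne 0$. The polynomials $g_1$ and $g_2$ are coprime, since $g$ is irreducible. The rational function $s = -g_1/g_2$ has degree four and a double pole at infinity. Inertia at $s = \infty$ consists of even permutations, so $g_2$ has a double root. After a rational translation of $X$ and a rational affine change of $s$, we have
\[
g = X^4 + aX^3 + sX^2 + cX + d, \qquad a,c,d \in \bQ, \quad d \ne 0.
\]
By Lemma \ref{separable}, the function $X^2 + aX + cX^{-1} + dX^{-2}$ has two ramification points of index three. They are double zeros of
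\[
2X^4 + aX^3 - cX - 2d.
\]
This polynomial is therefore twice the square of a monic quadratic over $\bQ$, so $-d$ is a rational square. On the other hand, \eqref{IJ} shows that the leading term of $\Delta(g)$ in $s$ is $16ds^4$. As $D\Delta(g)$ is a square in $\bQ[s]$, the number $Dd$ is a rational square too. Hence $D=-1$.
\end{proof}

We now count the pairs $(u,s)$. By compactness, we may suppose that $(u/\rho, s/\rho^2)$ lies in a small neighbourhood of a given real point $(u_1,s_1) \ne (0,0)$.

First let $u_1 \ne 0$, and put $\ell = s - s_1u^2/u_1^2$. As $W$ has no repeated factor, we have $|w| \gg \rho^4 |\ell|$. By \eqref{Lambda}, it follows that $\Lambda \gg \rho \max(1,|\ell|)$. When $\rho \asymp T \ll Z$, there are $O(T)$ choices for $u$ and then $O(Z/T)$ for $s$. The total is $O(Z \log (2Z))$.

Now let $u_1 = 0$. Then $|s| \asymp \rho^2$, and Lemma \ref{separable} gives
\begin{equation} \label{wlower}
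|w| \gg \rho^4u^2.
\end{equation}
The limiting polynomial $X^4 + p_1s_1X^2 + r_1s_1^2$ is even and is not $X^4$. It therefore has no triple root, and $\sigma_3 \gg \rho$.

Suppose that $r_1 \ne 0$. We claim that $\sigma_2 \gg |u|$. This is clear if the limiting polynomial is separable. If not, it has two double roots, one the negative of the other. Scale so that $s = \pm1$. For small $u$, the polynomial $g$ is then a product of two quadratics with coefficients analytic in $u$, one for each double root. The substitution $(X,u) \mapsto (-X,-u)$ preserves $g$ and exchanges the factors, so their discriminants vanish to the same order at $u=0$. The two small distances between roots are thus comparable. Undoing the scaling, we get $|w| \asymp \rho^4\sigma_2^2$, and the claim follows from \eqref{wlower}. Now \eqref{Lambda} gives $\Lambda \gg |s| \max(1,|u|)$, which allows $O(Z \log (2Z))$ pairs.

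Suppose finally that $r_1 = 0$, so that $\theta_D = 5/4$ by Lemma \ref{minusone}. From \eqref{Lambda} and \eqref{wlower} we have $\Lambda \gg \max(|s|, |s|^{1/2}u^2)$. The number of pairs is
\[
\ll \sum_{0 < |s| \ll Z} (1 + Z^{1/2}|s|^{-1/4}) \ll Z^{5/4}.
\]
So \eqref{goal} holds in Case II.

\subsection{Case III}

The two special points are the zeros of an irreducible quadratic form $x(u,v)$. This form divides $p$ and $q$, and its square divides $r$. Choose $u$ proportional to $q/x$, complete the square, and rescale $x$, so that $x = u^2 - \delta v^2$ with $\delta \in \bQ$ not a square. Put $y = ux$ and $z = vx$. Then
\[
g = X^4 + p_1xX^2 + q_1yX + r_1x^2, \qquad y^2 - \delta z^2 = x^3,
\]
where $p_1,q_1,r_1 \in \bQ$ and $q_1r_1 \ne 0$. At the points being counted, $x$ is non-zero, and $x$, $y$ and hence $z$ have bounded denominators. Also $\rho \asymp |x|^{1/2} + |y|^{1/3}$ and $z \ll \rho^3$.

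By \eqref{IJ}, we have $I = (p_1^2 + 12r_1)x^2$. The constant $p_1^2 + 12r_1$ is non-zero, for otherwise $27\Delta(g) = -J^2$ and $D=-3$. So $g$ has no triple root when $x \ne 0$, and it is separable when $x=0$ and $y \ne 0$. By homogeneity and compactness, $\sigma_3 \gg \rho$. Thus $\Lambda \gg \rho^2$, and so $x \ll Z$ and $y,z \ll Z^{3/2}$.

For each $x$, the equation $y^2 - \delta z^2 = x^3$ has $O(Z^\eps)$ solutions in this range. Indeed, after clearing denominators, there are $O(Z^\eps)$ ideals of the required norm in $\bQ(\sqrt \delta)$, each with $O(\log (2Z))$ generators of the permitted size. As $(u,v) = (y/x,z/x)$, we obtain $\cK(C;Z) \ll Z^{1+\eps}$.

This establishes \eqref{goal} in every case. By \eqref{transfer}, Proposition \ref{proper} follows, and with it the upper bounds in Theorems \ref{main} and \ref{twists}.

\section{Lower bounds} \label{lower}

\subsection{Constructions for each $D$}

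We use the following families, whose discriminants can be checked from \eqref{IJ}. The first comes from a construction of Hilbert, as in \cite[\S 2]{BBM}. The second is the one met in Lemma \ref{minusone}, and the third has $I=0$.
\begin{align}
\label{fam1} &X^4 - 8uX^3 + 18u^2X^2 + Dv^2, & \Delta &= 256Dv^2(27u^4 + Dv^2)^2, \\
\label{fam2} &X^4 + 8uX^3 + vX^2 + 16u^3X - 4u^4, & \Delta &= -64u^4(v^2 - 432u^4)^2, \\
\label{fam3} &X^4 + 4uX^3 + 6vX^2 + cX + uc - 3v^2, & \Delta &= -J^2/27.
\end{align}

Each family has a primitive member with integer parameters. To see this, put $u=1$, and in \eqref{fam3} also put $v=0$. We obtain three plane curves, which are absolutely irreducible: the first because $X^2-8X+18$ is not a square, and the others because they are linear in the remaining parameter, with coprime coefficients. The quartic has a root of multiplicity exactly three at the respective smooth points
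\[
X = 3, \ Dv^2 = -27; \qquad X = \sqrt3 - 1, \ v = -12\sqrt3; \qquad X = 0, \ c = 0.
\]
So each monodromy group is transitive and contains a $3$-cycle, and therefore contains $A_4$. Hilbert's irreducibility theorem now provides a primitive member $f_0$.

By Chebotarev's theorem, there are two primes not dividing $\Delta(f_0)$ modulo which $f_0$ has factorisation types $(3,1)$ and $(2,2)$. Let $m$ be their product. If $f \equiv f_0 \pmod m$ is monic, then $G_f$ contains a $3$-cycle and a double transposition, so $f$ is primitive. We therefore restrict the parameters to the residue classes modulo $m$ of those of $f_0$.

Let $\eta > 0$ be small in terms of $m$ and $D$. In \eqref{fam1}, taking $1 \le u,v \le \eta \sqrt H$ gives $F_D(H) \gg H$. In \eqref{fam2}, taking $1 \le u \le \eta H^{1/4}$ and $1 \le v \le H$ gives $F_{-1}(H) \gg H^{5/4}$. In \eqref{fam3}, take $u,v \in [\eta H, 2\eta H]$, and let $c$ be the least integer in its residue class with $c \ge 3v^2/u$. Then
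\[
0 < c \le 12\eta H + m, \qquad 0 \le uc - 3v^2 \le 2m\eta H,
\]
so the height is at most $H$, and $F_{-3}(H) \gg H^2$. Theorem \ref{twists} is now proved.

\subsection{A single $A_4$ field}

The polynomial $X^4 - X^3 - 7X^2 + 2X + 9$ has discriminant $163^2$. It has no rational root, it has an irreducible cubic factor modulo $2$, and it is negative at $-3/2$. It therefore defines a totally real quartic field $K$ with group $A_4$. By \cite[Theorem 1.1]{Wid}, the number of algebraic integers in $K$ whose characteristic polynomial has Mahler measure at most $T$ has order $T(\log T)^3$. Only $O(T^{1/4})$ of them are rational, and the others generate $K$. Taking $T$ to be a small multiple of $H$ gives $N_{A_4}(H) \gg H(\log H)^3$, which completes the proof of Theorem \ref{main}.

\end{document}
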